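\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate,a4,parskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\qed}{\hfill\ensuremath{\Box}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{On potential density and unirationality of elliptic surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every odd prime $p$ we construct a simply connected elliptic surface over $\F_p(s)$, without multiple fibres, whose points over any finite extension lie in finitely many fibres. Thus the analogue of Campana's conjecture on potential density fails over global function fields. The same construction gives a smooth family of simply connected supersingular surfaces in which one member is unirational, while the general member contains only finitely many rational curves. The surfaces are twists of Frobenius base changes. The proofs turn the failure of Szpiro's inequality into a supply of one-forms.
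\end{abstract}

\section{Introduction}

Our starting point is Szpiro's inequality in characteristic $p$.

\begin{Theorem}[Pesenti--Szpiro \cite{PS}]\label{Thm:PS}
Let $X$ be a non-isotrivial elliptic surface with section over $\PP^1$. Let $e(X)$ be its Euler number, $\mathcal N$ its conductor and $p^n$ the degree of inseparability of its $j$-map. Then
\[
e(X)\leq 6\,p^n(\deg\mathcal N-2).
\]
\end{Theorem}

Sch\"utt and Schweizer \cite{SS} showed that the Davenport--Stothers inequality fails in characteristic $p>3$, and that the factor $p^n$ is responsible: every counterexample comes from a Frobenius base change. Their basic examples are unirational, hence \emph{supersingular} in the sense that $\rho=b_2$. We show that the twists of such surfaces behave very differently. This bears on two conjectures.

The first is Campana's conjecture that special varieties over number fields have potentially dense rational points \cite{Ca}. An elliptic surface over $\PP^1$ without multiple fibres is special. The classical way to confine the points of an elliptic surface to finitely many fibres uses several multiple fibres \cite{CSS}, and the conjecture says that there is no other way. One can ask the same question over the global fields of characteristic $p$.

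The second is Shioda's conjecture that simply connected supersingular surfaces are unirational \cite{Sh2}. Church \cite{Ch} found counterexamples of general type, and Kloosterman \cite{Kl} notes that it is unclear whether his method extends to Kodaira dimension one. Work on the positive side concerns K3 surfaces and exploits that an elliptic supersingular K3 surface has a continuous family of twists \cite{Ar,Fa,Li,BL}. The attempt in \cite{Li} to transport unirationality along this family by purely inseparable multisections fails \cite{BL}. Zou \cite{Zo} recently used the rational multisections of the twists to prove unirationality for Artin invariant at most nine. Beyond K3 surfaces, one may ask whether twisting preserves unirationality, or at least the existence of a rational multisection.

The following theorem answers these questions in the negative. A \emph{multisection} is an integral curve $C$ which dominates the base. We write $\deg C$ for its degree over the base and $g(C)$ for its geometric genus.

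\begin{Theorem}\label{Thm:main}
Let $p$ be an odd prime and $a\geq0$ an integer. There is a smooth projective family of elliptic surfaces $Y_c\to\PP^1$, parametrised by an affine space $\A$ over $\F_p$, with the following properties.
\begin{enumerate}[(a)]
\item Every geometric member $Y_c$ is simply connected, supersingular, of Kodaira dimension one and without multiple fibres. Its Jacobian fibration is $Y_0$.
\item The surface $Y_0$ is unirational.
\item There is a dense open cone in $\A$, containing an $\F_p$-point, such that for every geometric point $c$ of this cone and every multisection $C\subset Y_c$,
\[
2g(C)-2\geq a\,\deg C.
\]
In particular, the only rational curves on $Y_c$ are the components of its singular fibres.
\item Let $K=\F_p(s)$. There is a point $c\in\A(K)$ such that for every finite extension $L/K$, separable or not, the set $Y_c(L)$ is contained in finitely many fibres of $Y_c\to\PP^1$.
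\end{enumerate}
\end{Theorem}

By (d), potential density fails over the global field $\F_p(s)$. By (a)--(c), there is a family of simply connected supersingular surfaces over the affine line whose member at $0$ is unirational and whose other members are not even uniruled. These members contradict Shioda's conjecture over $\overline\F_p$.

The general statements behind the theorem are Propositions \ref{Prop:twists}, \ref{Prop:genus} and \ref{Prop:height}. The last one is a height inequality for all algebraic points. Theorem \ref{Thm:main} is deduced from them in Section \ref{s:examples}.

The idea is as follows. A Frobenius base change which violates the characteristic zero form of Theorem \ref{Thm:PS} by a wide margin carries many regular one-forms. They are all proportional, so they do not prevent rational curves. After a general twist, they generate the cotangent bundle at the generic point.

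Some ingredients are known. The one-form $\eta$ of Section \ref{s:frob} and the Artin--Schreier description of the Verschiebung underlie the $p$-descents of Voloch \cite{Vo} and Ulmer \cite{U1}. R\"ossler \cite{Ro} uses related positivity arguments to study purely inseparable points. Bounding curves and heights by differential forms is the method of Grauert and Bogomolov, which Church also follows. Over $\mathbb C$, elliptic surfaces with few rational curves were obtained in other ways by Bogomolov--Tschinkel and by Ulmer (see \cite{U3}).

Sections \ref{s:frob} and \ref{s:twists} introduce the surfaces, and Section \ref{s:forms} computes their one-forms. These are applied to multisections in Section \ref{s:multi} and to rational points in Section \ref{s:points}. Section \ref{s:examples} supplies examples for all odd $p$, and Section \ref{s:3} gives an explicit equation in characteristic $3$. Section \ref{s:2} lists the cases which remain open.

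\section{The Frobenius base change}\label{s:frob}

Let $k$ be an algebraically closed field of characteristic $p>2$, and let $B=\PP^1_k$. We fix a relatively minimal, semi-stable elliptic surface $X\to B$ with section and with at least one singular fibre. Its generic fibre is $E$, and $S\subset B$ is the set of cusps, i.e.\ of points with singular fibre. Let $\omega$ be the line bundle of invariant differentials, of degree $\chi=e(X)/12>0$. If $X$ is defined over $\F_p$, then so are all the constructions below.

We use the Hasse invariant and the Kodaira--Spencer class,
\[
A\in H^0(B,\omega^{p-1}),\qquad \kappa\in H^0(B,\omega^{-2}\otimes\Omega_B(S)).
\]
Over the completion at a cusp, $E$ is a Tate curve $\mathbb G_m/q^\Z$. If $\omega$ is trivialised by the canonical differential, then $A=1$ and $\kappa=dq/q$ there \cite[Ch.~10, 12]{KM}. The zero set $Z$ of $A$ is therefore finite, non-empty and disjoint from $S$. It consists of the points with supersingular fibre. Put $B_0=B\setminus(S\cup Z)$. We assume throughout:
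\begin{equation}\label{eq:hyp}
\kappa \text{ does not vanish at any point of } Z.
\end{equation}
Then $X$ induces the universal deformation of each supersingular fibre. By Igusa's theorem \cite[12.4.3]{KM}, $A$ has simple zeroes. Together with $\kappa\neq0$ this gives
\begin{equation}\label{eq:count}
\#Z=(p-1)\chi,\qquad \#S\geq2\chi+2.
\end{equation}

Let $E'=E^{(p)}$ be the pull-back of $E$ by the absolute Frobenius of $B$, and let $X'\to B$ be its relatively minimal model. This surface is semi-stable with the same cusps, and its bundle of invariant differentials is $\omega^p$. Put
\[
M=\omega^p(-S),\qquad m=\deg M=p\chi-\#S.
\]
\emph{We assume that $m>0$.} This says that $e(X')>12\deg\mathcal N$, which is impossible in characteristic zero.

Let $G$ and $G'$ be the identity components of the N\'eron models of $E$ and $E'$. Then $G'$ is the Frobenius pull-back of $G$. Pull-back of absolute differentials along the projection $G'\to G$ kills $\Omega_B$, so it factors through $\Omega_{G/B}$. The invariant differential of $G$ thus pulls back to an \emph{absolute} one-form
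\[
\eta\in H^0(G',\Omega_{G'/k}\otimes\omega^{-p}).
\]
It lifts the invariant differential of $G'/B$. Pulling back the addition formula for the invariant differential of $G$, we obtain
\begin{equation}\label{eq:add}
(P+Q)^*\eta=P^*\eta+Q^*\eta
\end{equation}
for points $P,Q$ of $G'$ with values in any $B$-scheme.

\begin{Lemma}\label{Lem:cusp}
Let $t$ be a uniformiser at a cusp, and write $E'=\mathbb G_m/q^{p\Z}$ over $k((t))$. If $Q$ is the class of $\tau\in k((t))^*$, then $Q^*\eta=d\tau/\tau$. Moreover, $t\eta$ is regular on $X'$ along the fibre at the cusp.
\end{Lemma}

\emph{Proof:} In Tate's coordinates, $\eta=dx/(2y+x)$ and $Q=(x(\tau,q^p),y(\tau,q^p))$. We have $d(q^p)=0$ and $\tau\,\partial x/\partial\tau=2y+x$. This gives the formula if $2Q\neq0$, and then for all $Q$ by (\ref{eq:add}).

Each component of the fibre is the translate of the identity component by a section $Q$ over the henselisation. Translation by $Q$ changes $\eta$ by $Q^*\eta$, which has at most a simple pole. Hence $t\eta$ is regular at the generic point of each component. Since $X'$ is smooth, it is regular along the whole fibre. \qed

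Consider the finite flat group scheme
\[
N=\{z\in\omega:\ z^p=Az\}
\]
over $B$. It is \'etale away from $Z$. Over $B\setminus S$, it is isomorphic to the kernel of the Verschiebung $V:G'\to G$. Indeed, $\ker V$ is Cartier dual to the kernel of Frobenius. The latter has height one, with Lie algebra $\omega^{-1}$ and $p$-operation $A$ \cite[12.4]{KM}. Its characters are the homomorphisms of $p$-Lie algebras to $\operatorname{Lie}\mathbb G_m$, and these are the points of $N$.

Hence $N$ acts on $X'$ by translations over $B\setminus S$. Since $N$ is \'etale at the cusps and $X'$ is minimal, the action extends to all of $X'$.

\begin{Lemma}\label{Lem:ker}
The isomorphism $N\cong\ker V$ can be normalised, by a factor in $\F_p^*$, so that the point $P$ with coordinate $z$ satisfies $P^*\eta=z\kappa/A$ over $B_0$.
\end{Lemma}

\emph{Proof:} Over $B_0$, the complement of the zero section in $N$ is an $\F_p^*$-torsor. On it, $P^*\eta/z$ is invariant by (\ref{eq:add}). So $P^*\eta/z$ comes from a rational section of $\omega^{-p-1}\otimes\Omega_B$, which we can identify at a cusp. There $\ker V$ is generated by the class of $q$ in $\mathbb G_m/q^{p\Z}$. Its coordinate $z$ lies in $\F_p^*$ because $A=1$, and $P^*\eta=dq/q=\kappa$ by Lemma \ref{Lem:cusp}. \qed

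\section{Twists}\label{s:twists}

Let $\A$ be the affine space of sections $c\in H^0(B,\omega^p)$. The equation
\[
z^p-Az=c
\]
defines an $N$-torsor $\widetilde B\to B\times\A$. The group $N$ acts freely on $\WW=X'\times_B\widetilde B$, by translation on both factors. We define
\[
\pi:\WW\to\YY=\WW/N,\qquad f:\YY\to B\times\A.
\]
Since $N$ is finite flat and $\WW$ is projective over $\A$, the quotient exists and is projective over $\A$. Its formation commutes with base change, $\pi$ is an $N$-torsor, and
\begin{equation}\label{eq:cart}
\WW=\YY\times_{B\times\A}\widetilde B.
\end{equation}
We write $Y_c$ for the fibre above $c\in\A$. Thus $Y_0=X'$.

\begin{Proposition}[Thm.~\ref{Thm:main} (a)]\label{Prop:twists}
The morphism $\YY\to\A$ is smooth. Each $Y_c$ is a relatively minimal elliptic surface with Jacobian fibration $X'$ and with the same fibres as $X'$. It is simply connected, of Kodaira dimension one, and satisfies $\rho(Y_c)=\rho(X')$ and $b_2(Y_c)=b_2(X')$.
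\end{Proposition}

\emph{Proof:} Away from the cusps, $f$ is a torsor under the elliptic curve $G'$, so it is smooth. Near the cusps, $\widetilde B$ is \'etale over $B\times\A$, so $\YY$ is \'etale locally isomorphic to $X'\times\A$ by (\ref{eq:cart}). This gives smoothness and the statements on the fibres and the Jacobian.

The numbers $b_2$ and $\chi(\OO)=p\chi$ are constant in the family. As there are no multiple fibres, the canonical class is $p\chi-2>0$ times the fibre class. The Shioda--Tate formula expresses $\rho(Y_c)$ through the fibre components and the rank of $\operatorname{Pic}^0$ of the generic fibre. By Tsen's theorem, this group is the Mordell--Weil group of $E'$. Hence $\rho(Y_c)=\rho(X')$.

All fibres of $Y_c\to B$ are reduced and $B$ is simply connected. By \cite[X.1.4]{SGA}, the fundamental group of every geometric fibre surjects onto $\pi_1(Y_c)$. Taking a supersingular fibre, we see that $\pi_1(Y_c)$ is abelian of order prime to $p$. If it is non-trivial, there is a torsion line bundle $\mathcal L$ which is non-trivial on the generic fibre. Then $h^0(\mathcal L)=0$ and $\chi(\mathcal L)=p\chi>0$, so $K_{Y_c}\otimes\mathcal L^{-1}$ has a non-zero section. Restriction to the generic fibre shows that $\mathcal L$ is trivial there, a contradiction. \qed

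\section{One-forms on the twists}\label{s:forms}

Over $B_0$, the map $\pi$ is \'etale. By (\ref{eq:add}) and Lemma \ref{Lem:ker}, the form $\eta-z\kappa/A$ on $\WW$ is $N$-invariant. It descends to a one-form $\theta$ on $\YY$ over $B_0$, with values in $\omega^{-p}$:
\[
\pi^*\theta=\eta-z\kappa/A.
\]
Over $B_0$, the image of $\theta$ generates the relative differentials of $f$. We have to find its poles.

Near a point $b\in Z$ we trivialise $\omega$. Then $A$ is a uniformiser at $b$, and $c$ is a function on an open subset of $B\times\A$. By (\ref{eq:hyp}), we can write
\[
\kappa=h\,dA,\qquad h(b)\neq0.
\]
The polar part of $h\,dc/A$ is independent of the trivialisation. Here $dc$ is the total differential on $B\times\A$.

\begin{Lemma}\label{Lem:poles}
\begin{enumerate}[(a)]
\item If $t$ is a uniformiser at a cusp, then $t\theta$ is regular above the cusp.
\item Above $b\in Z$, the form $\theta-h\,dc/A$ is regular.
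\end{enumerate}
\end{Lemma}

\emph{Proof:} (a) Above a cusp, $\pi$ is \'etale, $A$ is a unit and $\kappa$ has at most a simple pole. So the claim follows from Lemma \ref{Lem:cusp}.

(b) On $\WW$ we have $dc=-A\,dz-z\,dA$. Therefore
\[
\pi^*(\theta-h\,dc/A)=\eta+h\,dz,
\]
which is regular above $b$. As $\pi$ is not \'etale here, we must check that a rational one-form $\alpha$ on $\YY$ with regular pull-back is itself regular.

It suffices to work in the local ring $R$ at the generic point of the divisor $f^{-1}(\{b\}\times\A)$. The map $f$ is smooth there, and $c\mapsto c(b)$ is a non-zero linear form on $\A$. Hence $\Omega_{R/k}$ has a basis $dA,dc,\beta_1,\dots,\beta_l$. By (\ref{eq:cart}), the corresponding ring of $\WW$ is
\[
R'=R[z]/(z^p-Az-c),
\]
and $\Omega_{R'/k}$ has the basis $dA,dz,\beta_1,\dots,\beta_l$. If $\alpha=\alpha_1dA+\alpha_2dc+\sum\lambda_j\beta_j$, then
\[
\pi^*\alpha=(\alpha_1-z\alpha_2)\,dA-A\alpha_2\,dz+\sum\lambda_j\beta_j.
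\]
The ring $R'$ is free over $R$ with basis $1,z,\dots,z^{p-1}$. So if $\pi^*\alpha$ is regular, then $\alpha_1$, $\alpha_2$ and all $\lambda_j$ lie in $R$. \qed

Let $\Lambda\subset\A$ be a point or a line, and let $\YY_\Lambda$ be the restricted family. The statements of Lemma \ref{Lem:poles} restrict to $\YY_\Lambda$. Define a sheaf $\VV$ on $B\times\Lambda$ whose local sections are the pairs $(w,\alpha)$ with
\[
w\in M,\qquad \alpha\in\Omega_{B\times\Lambda}(Z),\qquad \alpha+w\,h\,dc/A\ \text{ regular along } Z\times\Lambda.
\]
It is an extension
\begin{equation}\label{eq:ext}
0\to\Omega_{B\times\Lambda}\to\VV\to M\to0.
\end{equation}
By Lemma \ref{Lem:poles}, each form $w\theta+\alpha$ is regular. We have proved:

\begin{Proposition}\label{Prop:V}
The rule $(w,\alpha)\mapsto w\theta+\alpha$ defines a homomorphism $f^*\VV\to\Omega_{\YY_\Lambda/k}$ which is an isomorphism over $B_0$.
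\end{Proposition}

Up to sign, the class of (\ref{eq:ext}) is represented by the polar parts of $h\,dc/A$. We express it by Serre duality. Choose a coordinate $t$ on $B$ and identify $H^0(B,\OO(n))$ with the space $P_n$ of polynomials of degree at most $n$. For a fixed section $c\in H^0(B,\omega^p)$, let
\begin{align*}
\xi_c(w)&=\sum_{b\in Z}\Res_b\,(w\,h\,dc/A), & w&\in H^0(M)=P_m,\\
\psi_c(w)&=\sum_{b\in Z}\Res_b\,(w\,h\,c/A), & w&\in H^0(M\otimes\Omega_B)=P_{m-2}.
\end{align*}
Both functionals depend linearly on $c$. They give the class of (\ref{eq:ext}) as follows.
\begin{itemize}
\item If $\Lambda=\{c\}$, then $\VV$ is the extension of $M$ by $\Omega_B$ with class $\xi_c$.
\item If $\Lambda$ is the line $c=c_0+sc_1$, then $dc=dc_0+s\,dc_1+c_1\,ds$. So the restriction of $\VV$ to $s=0$ is the extension of $M$ by $\Omega_B\oplus\OO\,ds$ with class $(\xi_{c_0},\psi_{c_1})$.
\end{itemize}

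Let $\delta$ be the rank of the linear map $c\mapsto\xi_c$. Let $\nu$ be the dimension of the space of $v\in H^0(\omega\otimes\Omega_B)$ such that $Av=dc$ for some $c\in H^0(\omega^p)$. Clearly $\nu\leq\chi-1$.

\begin{Lemma}\label{Lem:rank}
The map $c\mapsto\psi_c$ is surjective onto $P_{m-2}^\vee$, and
\[
m+1\ \geq\ \delta\ \geq\ m+1-\nu\ \geq\ (p-1)\chi-\#S+2.
\]
\end{Lemma}

\emph{Proof:} By (\ref{eq:count}), we have $\#Z\geq m+1$. So the evaluations at the points of $Z$ span both $P_m^\vee$ and $P_{m-2}^\vee$. Since $h(b)\neq0$, the functional $\psi_c$ is a combination of these evaluations with coefficients $c(b)$, up to fixed non-zero factors. The same holds for $\xi_c$ with coefficients $dc(b)$.

The values $c(b)$ can be prescribed freely, because $\deg\omega^p\geq\#Z$. This proves the first claim. The forms $dc$ make up a space of dimension $(p\chi+1)-(\chi+1)=\#Z$. Those vanishing on $Z$ form a subspace of dimension $\nu$. So the vectors $(dc(b))_{b\in Z}$ fill a subspace of codimension $\nu$ in $k^Z$, and $\delta\geq m+1-\nu$. \qed

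\section{Conditions on multisections}\label{s:multi}

Let $1\leq r\leq m/2$. We call $\xi\in P_m^\vee$ \emph{$r$-regular} if for every non-zero $u\in P_r$ there is a $w\in P_{m-r}$ with $\xi(uw)\neq0$. This condition is open and invariant under scaling.

\begin{Lemma}\label{Lem:regular}
A subspace of $P_m^\vee$ of dimension greater than $2r$ contains an $r$-regular element. If the subspace is defined over $\F_p$, the element can be chosen over $\F_p$.
\end{Lemma}

\emph{Proof:} For $\xi\neq0$, let $i(\xi)$ be the least $i$ with $\xi(t^i)\neq0$. On a basis in echelon form, $i(\xi)$ takes more than $2r$ values. So some basis element has $r\leq i(\xi)\leq m-r$. If $u$ has exact degree $j\leq r$, then $w=t^{i(\xi)-j}$ lies in $P_{m-r}$ and $\xi(uw)\neq0$. \qed

\begin{Proposition}[Thm.~\ref{Thm:main} (c)]\label{Prop:genus}
If $\xi_c$ is $r$-regular, then every multisection $C$ of $Y_c$ satisfies
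\[
2g(C)-2\geq(r-1)\deg C.
\]
If $\delta>2r$, this holds for all $c$ in a dense open cone of $\A$. The cone has an $\F_p$-point if $X$ is defined over $\F_p$.
\end{Proposition}

\emph{Proof:} Take $\Lambda=\{c\}$ and apply $\Hom(-,\OO(r-2))$ to (\ref{eq:ext}). Since $r-2<m$, the space $\Hom(\VV,\OO(r-2))$ is the kernel of
\[
P_r=\Hom(\Omega_B,\OO(r-2))\to\operatorname{Ext}^1(M,\OO(r-2))=P_{m-r}^\vee,\qquad u\mapsto\xi_c(u\,\cdot\,).
\]
This kernel vanishes by assumption. Hence $\VV=\OO(a_1)\oplus\OO(a_2)$ with $a_1,a_2\geq r-1$.

Let $\varphi:\widetilde C\to Y_c$ be the normalisation of $C$. It is birational onto its image, so $\varphi^*\Omega_{Y_c}\to\Omega_{\widetilde C}$ is generically surjective. This is true whether or not $C$ is separable over $B$. The generic point of $C$ lies over $B_0$. By Proposition \ref{Prop:V}, one of the line bundles $\varphi^*f^*\OO(a_i)$ maps non-trivially to $\Omega_{\widetilde C}$. Comparing degrees gives the inequality. The other statements follow from Lemma \ref{Lem:regular}. \qed

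\section{Rational points}\label{s:points}

If $Y$ is a constant surface over $\F_p(s)$, a multisection and its Frobenius twists give points in infinitely many fibres. To exclude such points we let $c$ depend on $s$, so that $ds$ also takes part in the extension (\ref{eq:ext}).

Let $L$ be the function field of a smooth projective curve over $k$, of genus $g(L)$. For $b\in B(L)$, write $\deg_Lb$ for the degree of the corresponding map from the curve to $B$. It is zero if the map is constant.

\begin{Proposition}\label{Prop:height}
Suppose that $\delta\geq6$. Then there are $c_0,c_1\in H^0(B,\omega^p)$ and a constant $\gamma$ with the following property. Every closed point $P$ of the surface $Y=Y_{c_0+sc_1}$ over $k(s)$, with residue field $L$, satisfies
\[
\deg_Lf(P)\leq2g(L)-2+\gamma\,[L:k(s)].
\]
If $X$ is defined over $\F_p$, then $c_0$ and $c_1$ can be chosen over $\F_p$.
\end{Proposition}

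\emph{Proof:} We proceed in three steps.

\emph{Step 1: choice of the line.} By Lemma \ref{Lem:regular}, we can choose $c_0$ such that $\xi_{c_0}$ is $2$-regular. Then the three functionals $\xi_{c_0}(t^i\,\cdot\,)$, $i=0,1,2$, on $P_{m-2}$ are linearly independent. By Lemma \ref{Lem:rank}, $\dim P_{m-2}=m-1\geq4$, and there is a $c_1$ such that $\psi_{c_1}$ lies outside their span. Both choices can be made over $\F_p$ if $X$ is defined over $\F_p$.

Let $\Lambda$ be the line $c_0+sc_1$, and let $\VV_0$ be the restriction of $\VV$ to $s=0$. As in the proof of Proposition \ref{Prop:genus},
\[
\Hom(\VV_0,\OO)=\{(u,v)\in P_2\oplus k:\ \xi_{c_0}(u\,\cdot\,)+v\,\psi_{c_1}=0\}=0.
\]

\emph{Step 2: the forms.} By semicontinuity, the restriction of $\VV$ to $B_{k(s)}$ also has no non-zero map to $\OO$. So it is a sum of line bundles of positive degree, and $\VV\otimes\OO_B(-1)$ is globally generated on $B_{k(s)}$. Choose finitely many generating sections and clear their denominators in $s$. By Proposition \ref{Prop:V}, they give sections
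\[
\beta_1,\dots,\beta_n\in H^0\bigl(\YY_\Lambda,\ \Omega_{\YY_\Lambda/k}\otimes f^*\OO_B(-1)\bigr).
\]
These generate the sheaf at every point of the generic fibre $Y$ which lies over $B_0$.

Let $\overline\YY$ be a projective compactification of $\YY_\Lambda$ with a morphism to $B\times\PP^1$, such that the boundary is the Cartier divisor $D=\{s=\infty\}$. It need not be smooth. For some integer $\gamma\geq2$, all $\beta_j$ extend to sections of the coherent sheaf $\Omega_{\overline\YY/k}\otimes f^*\OO_B(-1)\otimes\OO(\gamma D)$.

\emph{Step 3: the inequality.} Let $C$ be the smooth projective curve with function field $L$. The point $P$ gives a morphism $\varphi:C\to\overline\YY$ which is birational onto its image. If $\deg_Lf(P)=0$, the inequality holds because $\gamma\geq2$. Otherwise $P$ lies over $B_0$. Since $\varphi^*\Omega_{\overline\YY/k}\to\Omega_C$ is generically surjective, some $\varphi^*\beta_j$ is non-zero. It is a section of a line bundle on $C$ of degree
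\[
2g(L)-2-\deg_Lf(P)+\gamma\,[L:k(s)].
\]
Hence this number is non-negative. \qed

\begin{Corollary}[Thm.~\ref{Thm:main} (d)]\label{Cor:points}
Let $X$ be defined over $\F_p$ with $\delta\geq6$, and regard $Y$ as a surface over $K=\F_p(s)$. Then for every finite extension $L/K$, the image of $Y(L)$ in $B(L)$ is finite.
\end{Corollary}

\emph{Proof:} Take $k=\overline\F_p$. A point $P\in Y(L)$ defines a closed point of $Y_{k(s)}$ with residue field $L_0\subset Lk$. We have $g(L_0)\leq g(Lk)$, and both $[Lk:L_0]$ and $[L_0:k(s)]$ are at most $[L:K]$. By Proposition \ref{Prop:height},
\[
\deg_{Lk}f(P)=[Lk:L_0]\,\deg_{L_0}f(P)
\]
is bounded independently of $P$. The global field $L$ has only finitely many elements of bounded degree. \qed

\section{Examples for all odd $p$}\label{s:examples}

It remains to find unirational surfaces $X$ with large $\delta$. For $d=p^n+1$, consider the Legendre surface
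\[
X_d:\quad y^2=x(x+1)(x+t^d),
\]
whose arithmetic was studied by Ulmer \cite{U2}. Since $d$ is even and prime to $p$, it has fibres of type $I_{2d}$ at $0$ and $\infty$, and of type $I_2$ at the $d$-th roots of unity. Hence
\[
\chi=d/2,\qquad \#S=d+2,\qquad m=(p-2)\,d/2-2.
\]
At a fibre of type $I_2$, the form $\kappa=dq/q$ is non-zero because $p$ is odd. As $\#S=2\chi+2$, the bundle $\omega^{-2}\otimes\Omega_B(S)$ has degree zero. So $\kappa$ has no zeroes at all, and (\ref{eq:hyp}) holds. Moreover $m>0$ if $n\geq2$.

\begin{Lemma}\label{Lem:delta}
For $n\geq2$, the surface $X_d$ has $\delta\geq(d-4)/3$.
\end{Lemma}

\emph{Proof:} If $p>3$, Lemma \ref{Lem:rank} gives $\delta\geq(p-3)\,d/2\geq d$.

If $p=3$, then $A=1+t^d$ and $d\equiv1\bmod3$. Let $v$ be a polynomial of degree at most $\chi-2$. The form $Av\,dt$ is exact only if $Av$ contains no monomial $t^i$ with $i\equiv2\bmod3$. Since $\deg v<d$, this forces $v\in k[t^3]$. Hence $\nu\leq(d+2)/6$, and
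\[
\delta\geq m+1-\nu\geq\frac d2-1-\frac{d+2}6=\frac{d-4}3. \qquad\Box
\]

\begin{Lemma}[Thm.~\ref{Thm:main} (b)]\label{Lem:unirat}
The surfaces $X_d$ and $X_d'$ are unirational.
\end{Lemma}

\emph{Proof:} By Shioda \cite{Sh1}, the Fermat surface $x_0^d-x_1^d=x_2^d-x_3^d$ of degree $d=p^n+1$ is unirational. On it, put
\[
u=\Bigl(\frac{x_0}{x_1}\Bigr)^{d/2},\qquad v=\Bigl(\frac{x_2}{x_3}\Bigr)^{p^nd/2},\qquad t=\frac{x_0^d-x_1^d}{x_1x_3^{p^n}}.
\]
Then $t^d=(u^2-1)(v^2-1)$. Therefore $x=u^2-1$ and $y=uv(u^2-1)$ satisfy the equation of $X_d$. The resulting rational map is dominant, since $u$ and $v$ are algebraically independent. Finally, the relative Frobenius $E\to E'$ gives a dominant rational map from $X_d$ to $X_d'$. \qed

\emph{Proof of Theorem \ref{Thm:main}:} By Lemma \ref{Lem:delta}, we can choose $X=X_d$ with $\delta\geq6$ and $\delta>2a+2$. Consider the family $\YY\to\A$ of Section \ref{s:twists}. Part (b) is Lemma \ref{Lem:unirat}. Unirational surfaces are supersingular \cite{Sh1}, so (a) follows from Proposition \ref{Prop:twists}. Part (c) is Proposition \ref{Prop:genus} with $r=a+1$, and (d) is Corollary \ref{Cor:points}. \qed

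\begin{Remark}
For $p\geq7$, one can start from the rational surface $X_2$. Here $\delta=p-3$ by Lemma \ref{Lem:rank}, and we obtain Theorem \ref{Thm:main} (a)--(c) with $a=(p-7)/2$ and $p_g(Y_c)=p-1$. Part (d) holds as well if $p\geq11$.
\end{Remark}

\begin{Remark}
Supersingularity plays no role in Sections \ref{s:multi} and \ref{s:points}. If $p\geq17$, then $\#S\leq12\chi$ gives $m>0$ and $\delta\geq(p-13)\chi+2\geq6$. So Proposition \ref{Prop:genus} (with $r=2$) and Proposition \ref{Prop:height} apply to every semi-stable surface $X$ which satisfies (\ref{eq:hyp}).
\end{Remark}

\section{Characteristic 3}\label{s:3}

In characteristic $3$, the twists have short equations. Write $E$ as $y^2=x^3+Ax^2+a_4x$. The function $w=y/x$ satisfies
\[
w^3-Aw=y+a_4\,y/x^2,
\]
and the last term vanishes at the origin. So $z^3-Az=y$ defines an \'etale $N$-torsor over $E$ which splits above the origin. It is geometrically connected, because no function on $E$ has a single simple pole. Hence it is the Verschiebung, with the action of $N$ determined up to sign. It follows that the surface $z^3-Az=y+c$ is birational to $Y_c$ or to $Y_{-c}$.

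\begin{Example}
Let $p=3$. The minimal model of
\[
\bigl(z^3-(1+t^{10})\,z-t^7\bigr)^2=x(x+1)(x+t^{10})
\]
is a simply connected supersingular elliptic surface with $p_g=14$. It has no multiple fibre and no rational multisection. It is a deformation of the unirational surface $y^2=x(x+1)(x+t^{30})$.
\end{Example}

\emph{Proof:} We take $X=X_{10}$ and $c=\pm t^7$, so that $m=3$. Up to a constant, $\kappa=dt/(t(t^{10}-1))$. The sections of $M$ are $t(t^{10}-1)\,w$ with $w\in P_3$. Since $A=1+t^{10}$, we obtain, up to a non-zero constant,
\[
\xi_c(w)=\sum_{b^{10}=-1}\frac{w(b)\,b^6}{b^{18}}=\sum_{b^{10}=-1}w(b)\,b^8.
\]
This is a non-zero multiple of the coefficient of $t^2$ in $w$. It is $1$-regular by the proof of Lemma \ref{Lem:regular}. Now apply Propositions \ref{Prop:twists} and \ref{Prop:genus} and Lemma \ref{Lem:unirat}. \qed

\section{Characteristic 2 and other open cases}\label{s:2}

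Our construction gives nothing in characteristic $2$, where (\ref{eq:count}) forces $m<0$. One would need twists of higher Frobenius base changes, and we have not computed their one-forms.

Nor does the method say anything about Shioda's conjecture for elliptic surfaces with a section, or for K3 surfaces of Artin invariant ten (the case left open in \cite{Zo}). These surfaces contain rational multisections, whereas Proposition \ref{Prop:genus} excludes all of them at once.

Finally, Theorem \ref{Thm:main} (d) does not contradict Campana's conjecture over number fields. The one-forms on which it rests exist only in positive characteristic. It shows that over global function fields, potential density is not determined by the multiple fibres and the fundamental group.

\begin{thebibliography}{SGA}

\bibitem[Ar]{Ar} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 543--567.

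\bibitem[BL]{BL} D.~Bragg, M.~Lieblich, \emph{Perfect points on curves of genus one and consequences for supersingular K3 surfaces}, Compos. Math. \textbf{158} (2022); arXiv:1904.04803.

\bibitem[Ca]{Ca} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem[Ch]{Ch} B.~Church, \emph{Obstructions to unirationality for product-quotient surfaces over $\overline\F_p$}, arXiv:2508.14876.

\bibitem[CSS]{CSS} J.-L.~Colliot-Th\'el\`ene, A.~Skorobogatov, P.~Swinnerton-Dyer, \emph{Double fibres and double covers: paucity of rational points}, Acta Arith. \textbf{79} (1997), 113--135.

\bibitem[Fa]{Fa} N.~Fakhruddin, \emph{On the Chow groups of supersingular varieties}, Canad. Math. Bull. \textbf{45} (2002), 204--212.

\bibitem[KM]{KM} N.~Katz, B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies \textbf{108}, Princeton, 1985.

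\bibitem[Kl]{Kl} R.~Kloosterman, \emph{Supersingular elliptic surfaces and infinitesimal Torelli}, arXiv:2604.12530.

\bibitem[Li]{Li} C.~Liedtke, \emph{Supersingular K3 surfaces are unirational}, Invent. Math. \textbf{200} (2015), 979--1014, and erratum.

\bibitem[PS]{PS} J.~Pesenti, L.~Szpiro, \emph{In\'egalit\'e du discriminant pour les pinceaux elliptiques \`a r\'eductions quelconques}, Compos. Math. \textbf{120} (2000), 83--117.

\bibitem[Ro]{Ro} D.~R\"ossler, \emph{On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic, II}, Algebra Number Theory \textbf{14} (2020), 1123--1173.

\bibitem[SS]{SS} M.~Sch\"utt, A.~Schweizer, \emph{On Davenport--Stothers inequalities and elliptic surfaces in positive characteristic}, Q. J. Math. \textbf{59} (2008), 499--522.

\bibitem[SGA]{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. \textbf{224}, Springer, 1971.

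\bibitem[Sh1]{Sh1} T.~Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. \textbf{211} (1974), 233--236.

\bibitem[Sh2]{Sh2} T.~Shioda, \emph{Some results on unirationality of algebraic surfaces}, Math. Ann. \textbf{230} (1977), 153--168.

\bibitem[U1]{U1} D.~Ulmer, \emph{$p$-descent in characteristic $p$}, Duke Math. J. \textbf{62} (1991), 237--265.

\bibitem[U2]{U2} D.~Ulmer, \emph{Explicit points on the Legendre curve}, J. Number Theory \textbf{136} (2014), 165--194.

\bibitem[U3]{U3} D.~Ulmer, \emph{Rational curves on elliptic surfaces}, J. Algebraic Geom. \textbf{26} (2017); arXiv:1407.7845.

\bibitem[Vo]{Vo} J.~F.~Voloch, \emph{Explicit $p$-descent for elliptic curves in characteristic $p$}, Compos. Math. \textbf{74} (1990), 247--258.

\bibitem[Zo]{Zo} H.~Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

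\end{thebibliography}

\end{document}
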